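\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ldim}{\operatorname{Ldim}}
\newcommand{\tdim}{\operatorname{tdim}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\eps}{\varepsilon}

\title{Littlestone Dimension Is at Most Nearly Linear\\ in Threshold Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shelah proved that a binary relation encodes arbitrarily deep binary trees if and only if it encodes arbitrarily long orders. In its quantitative form, due to Hodges (1981), the theorem says that a class of threshold dimension $k$ has Littlestone dimension $O(2^k)$. We improve this to $O(k\log^2k)$, which is optimal up to the logarithmic factors. We also prove that such a class realizes only $O_k(d^k)$ leaves of any decision tree of depth $d$, and the exponent $k$ is sharp.

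It follows that $\Ldim\le 2^{(1+o(1))\Ldim^*}$, where $\Ldim^*$ is the dual Littlestone dimension. This replaces the base $9$ in a recent theorem of Hatami and Lalov by the optimal base $2$. For graphs of threshold dimension at most $k$, it follows that the Erd\H{o}s--Hajnal exponent is $\Theta(1/k)$, and that the optimal number of parts in a stable regularity partition into $\eps$-good sets is $\eps^{-k+o(1)}$ when $k\ge2$.
\end{abstract}

\section{Introduction}

Let $\cH\subseteq\{0,1\}^{\cX}$ be a nonempty class of \emph{hypotheses} on a set $\cX$ of \emph{points}. A \emph{decision tree} of depth $d$ is a complete binary tree of depth $d$ whose internal nodes are labeled by points. A hypothesis $h$ determines a path from the root: at a node labeled $x$ it takes the edge numbered $h(x)$. We say that $h$ \emph{realizes} the leaf at the end of this path. Let $\rho_\cH(d)$ be the largest number of leaves realized by $\cH$ in a decision tree of depth $d$. This is Bhaskar's \emph{thicket shatter function}~\cite{Bha21}. The \emph{Littlestone dimension} of $\cH$ is
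\[
\Ldim(\cH)=\sup\{d:\rho_\cH(d)=2^d\}.
\]
It is the optimal mistake bound in online learning~\cite{Lit88}, and it is an instance of Shelah's $2$-rank in model theory~\cite{She90}.

The \emph{threshold dimension} $\tdim(\cH)$ is the supremum of the integers $k$ for which there are $h_1,\dots,h_k\in\cH$ and $x_1,\dots,x_k\in\cX$ with $h_i(x_j)=1$ if and only if $i\le j$. This configuration is the order property of model theory and the half-graph of graph theory. Throughout, $\log$ is the logarithm to base $2$.

\subsection{Previous results}

Shelah~\cite{She90} proved that the two dimensions are finite together. Hodges~\cite{Hod81} made this quantitative (see also \cite[Theorem~3]{ALMM19}): if $\tdim(\cH)=k\ge1$, then
\begin{equation}\label{eq:hodges}
\lfloor\log k\rfloor\ \le\ \Ldim(\cH)\ \le\ 2^{k+O(1)}.
\end{equation}
Thresholds on a linear order show that the lower bound is tight. The upper bound is the step that turns the exclusion of a half-graph into a bound on trees. It is used in the stable regularity lemma~\cite{MS14} and in the lower bound for private learning~\cite{ALMM19}. The exponential bound is still the one quoted in current work~\cite{CT26,HL26}, and we know of no earlier subexponential bound.

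Bhaskar~\cite{Bha21} proved that $\rho_\cH(d)\le\sum_{i\le\Ldim(\cH)}\binom di$. With \eqref{eq:hodges}, this bounds $\rho_\cH$ by a polynomial of degree $2^{k+O(1)}$.

The dual dimension $\Ldim^*(\cH)$ is the Littlestone dimension of the class obtained by exchanging points and hypotheses. Threshold dimension is unchanged by this exchange, so \eqref{eq:hodges} bounds $\Ldim$ by a double exponential in $\Ldim^*$. Answering a question of Malliaris and Moran~\cite{MM24}, Hatami and Lalov~\cite{HL26} recently showed that $\Ldim(\cH)\le\frac32\cdot9^{\Ldim^*(\cH)}$. The proof of that bound bypasses threshold dimension and does not improve \eqref{eq:hodges}.

\subsection{New results}

Our main theorem removes the exponential from \eqref{eq:hodges}.

\begin{theorem}\label{thm:main}
If $\tdim(\cH)\le k$, where $k\ge1$ is an integer, then
\[
\Ldim(\cH)\ \le\ 40000\,k\log^2(2k).
\]
\end{theorem}

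Thus a tree of depth $d$ with all leaves realized yields a half-graph of length $\Omega(d/\log^2d)$, where \eqref{eq:hodges} gives about $\log d$. The class $\{0,1\}^k$ has both dimensions equal to $k$, so the theorem is optimal up to a factor $O(\log^2k)$. We have not optimized constants.

Theorem~\ref{thm:main} follows from part (b) of the next theorem, which is a Sauer--Shelah lemma for decision trees in terms of threshold dimension.

\begin{theorem}\label{thm:count}
Let $k\ge1$ and $d\ge2$ be integers, and suppose that $\tdim(\cH)\le k$. Then
\begin{itemize}
\item[(a)] $\rho_\cH(d)\le C_k\,d^{\,k}$, where $C_k$ depends only on $k$;
\item[(b)] $\rho_\cH(d)\le d^{\,1800\,k\log(2k)}$.
\end{itemize}
\end{theorem}

The exponent in (a) is sharp. The indicator functions of the subsets of $\mathbb N$ of size at most $k$ have threshold dimension $k$, and they realize $\sum_{i\le k}\binom di$ leaves of the tree that queries $1,\dots,d$ in turn. Our constant $C_k$ is of tower type, so (a) does not imply (b).

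We give three applications.

\begin{corollary}[Duality]\label{cor:dual}
If $0\le\Ldim^*(\cH)=t<\infty$, then $\Ldim(\cH)\le80000\,(t+2)^2\,2^{t}$.
\end{corollary}

The base $2$ is optimal, since the class of all hypotheses on $2^t$ points has $\Ldim=2^t$ and $\Ldim^*=t$.

The dimensions of a graph are those of the class of indicator functions of its vertex neighborhoods. Malliaris and Shelah~\cite{MS14} proved that graphs of bounded threshold dimension have cliques or independent sets of polynomial size. The tree arguments for this fact (see also \cite{MT18,Bha21}), combined with \eqref{eq:hodges}, give an exponent that is exponentially small in $k$. The right order is $1/k$.

\begin{corollary}[Erd\H{o}s--Hajnal exponent]\label{cor:EH}
For each $k\ge1$ there is $c_k>0$ such that every $n$-vertex graph of threshold dimension at most $k$ has a clique or an independent set of size at least $c_kn^{1/(k+1)}$. For all large $n$, some such graph has no clique or independent set of size greater than $n^{6/k}$.
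\end{corollary}

A nonempty vertex set $W$ in a graph is \emph{$\eps$-good} if every vertex of the graph has at most $\eps|W|$ or at least $(1-\eps)|W|$ neighbors in $W$. Any two good sets have edge density close to $0$ or $1$, so a partition into good sets is a regularity partition with no irregular pairs~\cite{MS14}. Coregliano and Jeronimo~\cite{CJ26} determined the number of parts needed in terms of the Littlestone dimension $L$. It is $\eps^{-L+o(1)}$, and it is $(1+o(1))\eps^{-L-1}$ for equitable partitions. In terms of the excluded half-graph, these results and \eqref{eq:hodges} give the exponent $2^{k+O(1)}$. Theorem~\ref{thm:main} lowers this to $O(k\log^2k)$ in both cases. Without equitability we obtain the exact exponent.

\begin{corollary}[Stable regularity]\label{cor:reg}
Let $k\ge2$ and $0<\eps<1/(2k)$. Every finite graph of threshold dimension at most $k$ has a partition into $O_k\bigl(\eps^{-k}\log^k(1/\eps)\bigr)$ sets that are $\eps$-good. Some such graph requires $\Omega_k(\eps^{-k})$ parts.
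\end{corollary}

Theorem~\ref{thm:main} also applies directly to learning. A class of threshold dimension $k$ can be learned online with $O(k\log^2k)$ mistakes. Moran and Yan~\cite{MY26} showed that $O(L\log L)$ samples suffice to learn a class of Littlestone dimension $L$ with approximate differential privacy, for fixed accuracy, confidence and privacy parameters. Hence $O(k\log^3k)$ samples suffice.

\subsection{The idea of the proof}

Hodges' argument extends a half-graph one step at a time and loses half the depth of the tree at each step. We recombine two half-graphs instead.

Suppose that $A$ and $B$ are half-graphs, that the hypotheses of $A$ agree with one another on the points of $B$, and that the hypotheses of $B$ agree with one another on the points of $A$. The common values cut $A$ into two pieces $A_0,A_1$, and $B$ into two pieces $B_0,B_1$. Then $A_0$ and $B_1$ fit together into one half-graph, and so do $A_1$ and $B_0$. The total length is preserved. If some point separates the hypotheses of $A$ from those of $B$, it can be inserted into one of the two new half-graphs, and the total length increases. Arranging the required agreement by the pigeonhole principle proves Theorem~\ref{thm:count}(a).

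For part (b) we must arrange agreement cheaply. We show that it costs only a factor $d^{O(v)}$ in the number of leaves, where $v$ is a robust version of the VC dimension. We then recover this cost in one of two ways. If some recombination cuts $A$ into two substantial pieces, we gain from the convexity of the bound being proved. Otherwise $A$ is cut in only a few different ways. Then many hypotheses agree on $A$, and they shatter a set that lets us add $\Omega(v)$ steps at once.

\section{Ladders and branching nodes}\label{sec:prelim}

We say that a collection of hypotheses \emph{agrees} on a set $Y$ if all its members have the same restriction to $Y$.

A \emph{ladder of length $r\ge0$} consists of hypotheses $h_0,\dots,h_r$ and points $x_1,\dots,x_r$ such that
\[
h_i(x_j)=1\iff i<j.
\]
These are the extended thresholds of~\cite{HL26}. Dropping $h_r$ shows that a ladder in $\cH$ has length at most $\tdim(\cH)$. Any subset $x_{j_1},\dots,x_{j_s}$ of the points, with $j_1<\dots<j_s$, carries a \emph{subladder} of length $s$ with hypotheses $h_0,h_{j_1},\dots,h_{j_s}$.

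\begin{lemma}[Gluing]\label{lem:glue}
Let $A$ and $B$ be ladders of lengths $r$ and $s$, and let $b\in\{0,1\}$. Suppose that every hypothesis of $A$ equals $b$ on all points of $B$, and every hypothesis of $B$ equals $1-b$ on all points of $A$.
\begin{itemize}
\item[(i)] There is a ladder of length $r+s$ made of hypotheses and points of $A$ and $B$.
\item[(ii)] Suppose also that at some point $x$ all hypotheses of $A$ equal $b$ and all hypotheses of $B$ equal $1-b$. Then, using $x$ as well, there is a ladder of length $r+s+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Exchanging $A$ and $B$ if necessary, assume $b=1$. Write $A=(h_0,\dots,h_r;\,x_1,\dots,x_r)$ and $B=(g_0,\dots,g_s;\,y_1,\dots,y_s)$. The required ladders are
\begin{align*}
\text{(i)}\quad&(h_0,\dots,h_{r-1},g_0,\dots,g_s;\ x_1,\dots,x_r,y_1,\dots,y_s),\\
\text{(ii)}\quad&(h_0,\dots,h_{r},g_0,\dots,g_s;\ x_1,\dots,x_r,x,y_1,\dots,y_s).\qedhere
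\end{align*}
\end{proof}

Until the end of Section~\ref{sec:uniform}, fix a decision tree of depth $d\ge2$, and let $\Omega$ be the set of its leaves realized by $\cH$. For each leaf in $\Omega$ choose one hypothesis realizing it, and identify the leaf with that hypothesis. For $f\in\Omega$ and any internal node $x$, write $f(x)$ for the value of $f$ at the label of $x$. In this way we treat nodes as points. If $x$ is an ancestor of $f$, then $f(x)$ is the direction from $x$ to $f$. We know nothing about the other values $f(x)$.

For nonempty $G\subseteq\Omega$, let $\Br(G)$ be the set of \emph{branching nodes} of $G$: the internal nodes with members of $G$ in both child subtrees. There are $|G|-1$ of them. A \emph{ladder in $G$} is a ladder with hypotheses in $G$ and points in $\Br(G)$. Let $\ell(G)$ be the largest length of a ladder in $G$. Both $\Br$ and $\ell$ are monotone under inclusion. We have $\ell(G)\ge1$ whenever $|G|\ge2$, and
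\[
\ell(\Omega)\le\tdim(\cH).
\]

The next lemma is a counting version of Hodges' Ramsey lemma for trees~\cite{Hod81} and of the subadditivity used in~\cite{HL26}. It is also the familiar fact that the clique number of a cograph times its independence number is at least its number of vertices.

\begin{lemma}\label{lem:product}
Let $G\subseteq\Omega$ be nonempty and let $\chi:\Br(G)\to\{0,1\}$. There are nonempty $G^0,G^1\subseteq G$ such that $|G^0|\,|G^1|\ge|G|$ and $\chi$ equals $b$ on $\Br(G^b)$ for $b=0,1$.
\end{lemma}

\begin{proof}
Use induction on $|G|$. If $|G|=1$, take $G^0=G^1=G$. Otherwise the topmost branching node $x$ splits $G$ into two nonempty sets $U$ and $V$. By symmetry assume $\chi(x)=0$. Apply the induction hypothesis to $U$ and $V$. Put $G^0=U^0\cup V^0$, and let $G^1$ be the larger of $U^1$ and $V^1$. Then $\Br(G^0)=\{x\}\cup\Br(U^0)\cup\Br(V^0)$, and
$|G^0|\,|G^1|\ge|U^0|\,|U^1|+|V^0|\,|V^1|\ge|G|$.
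\end{proof}

A family of functions \emph{shatters} a finite set $S$ if its restrictions to $S$ form all of $\{0,1\}^S$. In that case it contains a ladder of length $|S|$ with point set $S$. We use the Sauer--Shelah lemma~\cite{Sau72,She72}: a subset of $\{0,1\}^n$ that shatters no set of $j+1$ coordinates has at most $\sum_{i\le j}\binom ni\le(n+1)^j$ members.

\section{The sharp exponent}\label{sec:sharp}

This section proves Theorem~\ref{thm:count}(a). It shows the recombination step in its simplest form. Section~\ref{sec:uniform} does not depend on it.

A \emph{$(q,0)$-set} is a set consisting of one leaf of $\Omega$. A \emph{$(q,r+1)$-set} is a union of $q$ many $(q,r)$-sets that lie in pairwise disjoint subtrees. Here a subtree consists of a node and all its descendants. A $(q,r)$-set has $q^r$ members, and it contains a $(q',r)$-set whenever $1\le q'\le q$. We have the following pigeonhole principle.
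\begin{itemize}
\item[(P)] If a $(cq,r)$-set is colored with at most $c$ colors, then it contains a monochromatic $(q,r)$-set.
\end{itemize}
Indeed, by induction on $r$, each of the $cq$ parts contains a monochromatic $(q,r-1)$-set, and $q$ of these sets have the same color.

\begin{lemma}\label{lem:wide}
Let $q\ge2$ and $r\ge1$. Every $F\subseteq\Omega$ with $|F|\ge q^rd^{r-1}$ contains a $(q,r)$-set.
\end{lemma}

\begin{proof}
Any $q$ leaves form a $(q,1)$-set. Assume the statement for $r$, put $N=q^rd^{r-1}\ge2$, and let $|F|\ge qdN$. Let $Z$ be the set of nodes whose subtrees contain at least $N$ members of $F$. It consists of internal nodes, contains the root, and is closed under taking ancestors.

If $Z$ contains $q$ nodes with pairwise disjoint subtrees, apply the induction hypothesis in each of these subtrees. Otherwise $Z$ is a union of at most $q-1$ paths from the root, so $|Z|\le(q-1)d$. There are then $|Z|+1\le qd$ nodes outside $Z$ whose parent is in $Z$. Their subtrees cover $F$, and each contains fewer than $N$ members of $F$. This contradicts $|F|\ge qdN$.
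\end{proof}

\begin{lemma}\label{lem:wideladder}
For every $r\ge0$ there is an integer $q_r\ge2$, depending only on $r$, such that every $(q_r,r)$-set $G$ has $\ell(G)\ge r$.
\end{lemma}

\begin{proof}
Take $q_0=2$. Given $q_r$, put $p=2^rq_r$ and $q_{r+1}=2^{p^r}p$. Let $G$ be a $(q_{r+1},r+1)$-set. It contains a $(q_{r+1},r)$-set $U$ and a $(p,r)$-set $V$ in disjoint subtrees. At the node $x\in\Br(G)$ where these subtrees separate, all members of $U$ take one value and all members of $V$ take the other.

Color the members of $U$ by their restrictions to $\Br(V)$. Since $|\Br(V)|<p^r$, (P) gives a $(q_r,r)$-set $U'\subseteq U$ that agrees on $\Br(V)$. Let $A$ be a ladder of length $r$ in $U'$. Next color the members of $V$ by their restrictions to the $r$ points of $A$. By (P), some $(q_r,r)$-set $V'\subseteq V$ agrees on these points. Let $B$ be a ladder of length $r$ in $V'$.

For $b\in\{0,1\}$, let $A_b$ be the subladder of $A$ on the points where the members of $V'$ equal $b$. Let $B_b$ be the subladder of $B$ on the points where the members of $U'$ equal $b$. Lemma~\ref{lem:glue} glues $A_{1-b}$ to $B_b$ for both values of $b$, and for one of these values it also inserts $x$. The two resulting ladders in $G$ have total length $2r+1$. One of them therefore has length at least $r+1$.
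\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}(a)]
Let $q=q_{k+1}$. Since $\ell(\Omega)\le k$, Lemma~\ref{lem:wideladder} shows that $\Omega$ contains no $(q,k+1)$-set. By Lemma~\ref{lem:wide}, $|\Omega|<q^{k+1}d^k$.
\end{proof}

\section{The uniform bound}\label{sec:uniform}

Put
\[
Q(j)=2^j\,j!\qquad\text{and}\qquad\alpha=1800\log d .
\]
The ratio $Q(j+1)/Q(j)=2(j+1)$ is at least $2$ and increases with $j$. Also,
\begin{equation}\label{eq:Q}
Q(i)\,Q(j)=Q(i+j)\Big/\binom{i+j}{i}.
\end{equation}

\begin{proposition}\label{prop:key}
Every nonempty $F\subseteq\Omega$ satisfies $|F|^{1/\alpha}\le Q(\ell(F))$.
\end{proposition}

To prove this, suppose that $F$ is a counterexample of minimum size. In Steps 1--4, write $k=\ell(F)$. Then $|F|\ge2$, so $k\ge1$. From $2^{k\alpha}\le Q(k)^\alpha<|F|\le2^d$ we get
\begin{equation}\label{eq:kd}
1800\,k<d .
\end{equation}
For $G\subseteq F$, call $\mu(G)=|G|/|F|$ the \emph{mass} of $G$. Put
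\[
m=d^3\qquad\text{and}\qquad M=m^2=d^6 .
\]

\subsection*{Step 1. The cost of agreement}

Call $S\subseteq\Br(F)$ \emph{heavily shattered} if, for every $\tau\in\{0,1\}^S$, the set
\[
F_\tau=\{f\in F: f|_S=\tau\}
\]
has mass at least $M^{-|S|}$. Fix a heavily shattered set $S$ of maximum size, and let $v=|S|$.

We have $v\ge1$. Otherwise, at every internal node, the members of $F$ in one of the two child subtrees have mass less than $1/M$. Walk down from the root, always discarding such a child. The walk ends at a single leaf of mass greater than $1-d/M>1/2$, which is impossible because $|F|\ge2$.

In particular, each $F_\tau$ is a proper subset of $F$. So Proposition~\ref{prop:key} holds for every nonempty subset of every $F_\tau$.

Call $G\subseteq F$ \emph{large} if $\mu(G)\ge M^{-3v}$, and put
\[
R=2^{v/100}.
\]
Then $R^\alpha=d^{18v}=M^{3v}$. Since $|F|^{1/\alpha}>Q(k)$, it follows that
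\begin{equation}\label{eq:large}
|G|^{1/\alpha}>Q(k)/R\qquad\text{for every large }G.
\end{equation}

\begin{claim}\label{cl:cell}
Let $G\subseteq F$ have mass at least $\frac12M^{-v}$, and let $Y\subseteq\Br(F)$ with $|Y|<m$. Then some large subset of $G$ agrees on $Y$.
\end{claim}

\begin{proof}
Partition $G$ into classes according to the restriction to $Y$. Let $j\ge v$, and consider the classes of mass at least $M^{-j-1}$. Their restrictions to $Y$ shatter no set of size $j+1$, since such a set would be heavily shattered and larger than $S$. By the Sauer--Shelah lemma there are at most $(|Y|+1)^j\le m^j$ of these classes.

If no class is large, then every class has mass in $[M^{-j-1},M^{-j})$ for some integer $j\ge3v$. Hence
\[
\mu(G)\le\sum_{j\ge3v}m^jM^{-j}=\sum_{j\ge3v}m^{-j}\le2m^{-v}M^{-v}<\tfrac12M^{-v},
\]
a contradiction.
\end{proof}

\subsection*{Step 2. One long ladder with many partners}

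Fix $\sigma\in\{0,1\}^S$ that takes each of the values $0$ and $1$ at least $\lfloor v/2\rfloor$ times.

\begin{claim}\label{cl:partners}
There is a ladder $A$ in $F_\sigma$ whose length $a\le k$ satisfies
\begin{equation}\label{eq:a}
2^{k-a}\le Q(k)/Q(a)<R,
\end{equation}
and there is a set $\Theta\subseteq\{0,1\}^S$ with $|\Theta|>2^{v-1}$, with the following property. For each $\tau\in\Theta$ there is a large set $G_\tau\subseteq F_\tau$ such that
\begin{itemize}
\item[(i)] the hypotheses of $A$ agree on $\Br(G_\tau)$;
\item[(ii)] the members of $G_\tau$ agree on the points of $A$.
\end{itemize}
\end{claim}

\begin{proof}
Let $\pi$ be the probability distribution on $F$ obtained by choosing $\tau\in\{0,1\}^S$ uniformly and then choosing a uniform member of $F_\tau$. For $y\in F$, let $P(y)$ be the set of ancestors of $y$ that lie in $\Br(F)$. Thus $|P(y)|\le d$. For $f,f'\in F$, put
\[
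D(f,f')=\{y\in F:\ f\text{ and }f'\text{ differ somewhere on }P(y)\}.
\]

Draw $10kd$ independent samples from $\pi$. A fixed set of $\pi$-measure greater than $1/(5k)$ is missed by all the samples with probability at most $e^{-2d}$. There are at most $4^d$ pairs $(f,f')$, and $4^de^{-2d}<1$. So we can fix samples that meet every set $D(f,f')$ of $\pi$-measure greater than $1/(5k)$. Let $Y$ be the union of the sets $P(y)$ over these samples $y$. By \eqref{eq:kd}, $|Y|\le10kd^2<m$. By the choice of the samples,
\begin{equation}\label{eq:net}
f|_Y=f'|_Y\quad\Longrightarrow\quad\pi(D(f,f'))\le\frac1{5k}.
\end{equation}

By Claim~\ref{cl:cell}, some large $E\subseteq F_\sigma$ agrees on $Y$. Let $A$ be a ladder in $E$ of length $a=\ell(E)\le k$, with hypotheses $h_0,\dots,h_a$. The minimality of $F$ and \eqref{eq:large} give $Q(a)\ge|E|^{1/\alpha}>Q(k)/R$. This proves \eqref{eq:a}.

Let $D=\bigcup_{i=1}^aD(h_0,h_i)$. By \eqref{eq:net}, $\pi(D)\le1/5$. Let $\Theta$ be the set of $\tau$ for which $|D\cap F_\tau|\le\frac12|F_\tau|$. By Markov's inequality, $|\Theta|\ge\frac35\cdot2^v$.

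For $\tau\in\Theta$, the set $F_\tau\setminus D$ has mass at least $\frac12M^{-v}$. The ladder $A$ has $a<m$ points, all in $\Br(F)$. So Claim~\ref{cl:cell} gives a large set $G_\tau\subseteq F_\tau\setminus D$ satisfying (ii). Each node of $\Br(G_\tau)$ lies in $P(y)$ for some $y\in G_\tau$. Since $y\notin D$, all the $h_i$ agree with $h_0$ at that node. This proves (i).
\end{proof}

For $\tau\in\Theta$, let $p_\tau\in\{0,1\}^a$ be the common restriction of the members of $G_\tau$ to the points of $A$. Let $s_\tau\le a/2$ be the smaller of the number of zeros and the number of ones in $p_\tau$.

\subsection*{Step 3. Every partner is almost constant on the ladder}

\begin{claim}\label{cl:lopsided}
For every $\tau\in\Theta$ we have $\binom{a}{s_\tau}<R^2$. Moreover, $R>2$.
\end{claim}

\begin{proof}
Fix $\tau\in\Theta$. For $b\in\{0,1\}$, let $A_b$ be the subladder of $A$ on the points where $p_\tau$ equals $b$, and let $a_b$ be its length. Thus $a_0+a_1=a$.

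Color each node of $\Br(G_\tau)$ by the common value of the hypotheses of $A$ at that node. Let $G^0,G^1\subseteq G_\tau$ be given by Lemma~\ref{lem:product}, and put $\ell_b=\ell(G^b)$. By \eqref{eq:large} and the minimality of $F$,
\begin{equation}\label{eq:split}
Q(k)/R\ <\ |G_\tau|^{1/\alpha}\ \le\ |G^0|^{1/\alpha}\,|G^1|^{1/\alpha}\ \le\ Q(\ell_0)\,Q(\ell_1).
\end{equation}

Let $B_b$ be a ladder of length $\ell_b$ in $G^b$. The hypotheses of $A_{1-b}$ equal $b$ on the points of $B_b$, and the hypotheses of $B_b$ equal $1-b$ on the points of $A_{1-b}$. Lemma~\ref{lem:glue}(i) glues them into a ladder in $F$. Therefore
\begin{equation}\label{eq:cross}
a_{1-b}+\ell_b\le k\qquad(b=0,1).
\end{equation}
Equivalently, $\ell_b\le a_b+(k-a)$. Since $a_b\le a$ and the ratios $Q(j+1)/Q(j)$ increase, this gives
\[
Q(\ell_b)\le Q(a_b+k-a)\le Q(a_b)\,\frac{Q(k)}{Q(a)}.
\]
Substitute this into \eqref{eq:split}, and use \eqref{eq:Q} and \eqref{eq:a}:
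\[
\frac{Q(k)}{R}\ <\ Q(a_0)Q(a_1)\,\frac{Q(k)^2}{Q(a)^2}
\ =\ \frac{Q(k)}{\binom a{s_\tau}}\cdot\frac{Q(k)}{Q(a)}
\ <\ \frac{Q(k)\,R}{\binom a{s_\tau}}.
\]
Hence $\binom a{s_\tau}<R^2$.

Now suppose that $R\le2$. Then $a=k$ by \eqref{eq:a}. Since $|\Theta|>2^{v-1}\ge1$, we may take $\tau\ne\sigma$ in the argument above. Choose $x\in S$ with $\sigma(x)\ne\tau(x)$, and let $b=\sigma(x)$. At $x$, the hypotheses of $A_{1-b}$ equal $b$ and the hypotheses of $B_b$ equal $1-b$. By Lemma~\ref{lem:glue}(ii), inequality \eqref{eq:cross} is strict for this $b$. Adding the two inequalities gives $\ell_0+\ell_1\le2k-a-1=k-1$. By \eqref{eq:Q},
\[
Q(\ell_0)Q(\ell_1)\le Q(k-1)\le Q(k)/2\le Q(k)/R,
\]
which contradicts \eqref{eq:split}.
\end{proof}

\subsection*{Step 4. Extending the ladder}

By Claim~\ref{cl:lopsided} we have $R>2$, that is, $v>100$. For every $\tau\in\Theta$, the same claim and the inequality $s_\tau\le a/2$ give
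\[
s_\tau+1\le2^{s_\tau}\le\binom a{s_\tau}<R^2 .
\]
So $s_\tau<v/50$, and $s_\tau$ takes fewer than $R^2$ different values. Each of these values $s$ accounts for at most $2\binom as<2R^2$ patterns $p_\tau$. Hence there are fewer than $2R^4$ different patterns $p_\tau$. Since $|\Theta|>2^{v-1}$, there are a pattern $p$ and a set $\Theta'\subseteq\Theta$ such that $p_\tau=p$ for all $\tau\in\Theta'$ and
\[
|\Theta'|>\frac{2^v}{4R^4}>\frac{2^v}{R^6}=2^{v-0.06v}.
\]

Let $b$ be a most frequent value in $p$, and let $A'$ be the subladder of $A$ on the points where $p$ equals $b$. By \eqref{eq:a} we have $k-a<v/100$. So the length of $A'$ is greater than
\[
k-\frac v{100}-\frac v{50}=k-0.03v .
\]

Let $S'=\{x\in S:\sigma(x)=1-b\}$ and $u=|S'|$. By the choice of $\sigma$ we have $u\ge(v-1)/2>0.49v$. Each element of $\{0,1\}^{S'}$ has $2^{v-u}$ extensions to $S$. So the number of distinct restrictions of members of $\Theta'$ to $S'$ is greater than
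\[
2^{u-0.06v}\ \ge\ 2^{7u/8}\ >\ \sum_{i\le u/4}\binom ui .
\]
The last step is the standard entropy bound on binomial sums: the binary entropy of $1/4$ is less than $0.82$. By the Sauer--Shelah lemma, $\Theta'$ shatters a set $S''\subseteq S'$ with $|S''|>u/4>0.12v$.

Each $G_\tau$ is a nonempty subset of $F_\tau$, so $\bigcup_{\tau\in\Theta'}G_\tau$ also shatters $S''$. Hence there is a ladder $B$ with point set $S''$ and with hypotheses in this union. These hypotheses restrict to $p$ on the points of $A$, so they equal $b$ on the points of $A'$. The hypotheses of $A'$ lie in $F_\sigma$, so they equal $1-b$ on $S''$. Since $S''\subseteq\Br(F)$, Lemma~\ref{lem:glue}(i) gives a ladder in $F$ of length greater than
\[
k-0.03v+0.12v>k .
\]
This contradicts $k=\ell(F)$ and proves Proposition~\ref{prop:key}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:count}(b)]
Let $\tdim(\cH)\le k$. Then $\ell(\Omega)\le k$, and $Q(k)\le(2k)^k$. Proposition~\ref{prop:key} gives
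\[
|\Omega|\le(2k)^{1800k\log d}=d^{\,1800k\log(2k)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $w=1800k\log(2k)$, and suppose that $\rho_\cH(d)=2^d$ with $d\ge2$. Theorem~\ref{thm:count}(b) gives $d/\log d\le w$. The function $t/\log t$ is strictly increasing for $t\ge3$, and its value at $t=2w\log w$ is at least $w$. Hence $d\le2w\log w$. Since $\log(2k)\le k$ for every positive integer $k$, we have $\log w\le11+2\log k\le11\log(2k)$. Therefore $d\le39600\,k\log^2(2k)$.
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
The class $\cH$ and its dual have the same threshold dimension. The lower bound in \eqref{eq:hodges}, applied to the dual, gives $\tdim(\cH)<2^{t+1}$. Apply Theorem~\ref{thm:main} with $k=2^{t+1}$.
\end{proof}

The next two proofs combine Theorem~\ref{thm:count}(a) with tree constructions that go back to Malliaris and Shelah~\cite{MS14}; see also~\cite{MT18,Bha21}.

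\begin{proof}[Proof of Corollary~\ref{cor:EH}]
Assume $n\ge2$. Arrange the vertices as the nodes of a binary tree, not necessarily complete, as follows. Put any vertex at the root. Recursively arrange its remaining non-neighbors below the $0$-edge and its neighbors below the $1$-edge. Let $d\ge2$ be the largest number of vertices on a branch. Each vertex on a branch is adjacent to all later vertices on that branch or to none of them. So the graph has a clique or an independent set of size at least $d/2$.

Extend this tree arbitrarily to a decision tree of depth $d$. The path determined by the neighborhood of a vertex passes through the node where that vertex was placed. Hence the neighborhoods of the childless vertices realize distinct leaves. By Theorem~\ref{thm:count}(a) there are at most $C_kd^k$ childless vertices. Thus $n\le C_kd^{k+1}$, which proves the first statement.

For the second statement, let $t=\lfloor k/2\rfloor+1$. A graph of threshold dimension at least $2t-1$ contains $K_{t,t}$ as a subgraph. So a graph with no $K_{t,t}$ has threshold dimension at most $2t-2\le k$, and it has no clique of size $2t$. In the random graph with edge probability $n^{-3/t}$, the expected number of copies of $K_{t,t}$ is at most $n^{2t}n^{-3t}=o(1)$. By the union bound, with high probability all independent sets have size $O(n^{3/t}\log n)$. This is less than $n^{6/k}$ for large $n$, because $t>k/2$.
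\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reg}]
Let the graph have $n$ vertices. Choose an integer $d=O_k(\eps^{-1}\log(1/\eps))$, with $d\ge2$, such that $N=C_kd^k$ satisfies $N^2e^{-\eps d/2}\le\eps/2$.

Start with the whole vertex set. Whenever a current set is not $(\eps/2)$-good, split it according to adjacency to a vertex that witnesses this. Each of the two parts has less than a $1-\eps/2$ fraction of its size. Stop splitting at depth $d$. Complete the resulting tree to a decision tree of depth $d$. Vertices in different final sets realize different leaves, so there are at most $N$ final sets by Theorem~\ref{thm:count}(a).

The final sets that are not $(\eps/2)$-good all lie at depth $d$. Their union $Z$ therefore satisfies
\[
|Z|\le Ne^{-\eps d/2}n\le\frac{\eps n}{2N}.
\]
The largest final set $W$ has size at least $n/N$. So it is $(\eps/2)$-good, and $|Z|\le\eps|W|/2$. It follows that $W\cup Z$ is $\eps$-good. Merging $Z$ into $W$ gives a partition into at most $N$ sets that are $\eps$-good.

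For the lower bound, let $q$ be the largest integer less than $1/(2\eps)$. Take the bipartite graph with left side $[q]^k$ and right side $[k]\times[q]$, in which $z$ is adjacent to $(i,c)$ when $z_i=c$. A graph of threshold dimension greater than $k$ has two adjacent vertices that both have degree greater than $k$. Here every left vertex has degree $k$, so the threshold dimension is at most $k$.

Let $W$ be an $\eps$-good set with at least half of its vertices on the left. For each $i\in[k]$, some vertex $(i,c_i)$ is adjacent to at least a $1/(2q)>\eps$ fraction of $W$, and hence to at least a $1-\eps$ fraction. The only common neighbor of these $k$ vertices is $(c_1,\dots,c_k)$. This single vertex therefore makes up at least a $1-k\eps>1/2$ fraction of $W$, so $|W|=1$.

In a partition into $\eps$-good sets, the parts with fewer than half of their vertices on the left contain at most $kq$ left vertices in total. So there are at least $\max\{1,q^k-kq\}=\Omega_k(\eps^{-k})$ parts.
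\end{proof}

\section{The remaining gap}

We do not know whether the factor $\log^2k$ in Theorem~\ref{thm:main} can be removed. A positive answer would also give $\Ldim=O(2^{\Ldim^*})$. Theorem~\ref{thm:count}(a) might suggest that even $\Ldim\le\tdim$ holds, but this is false.

\begin{example}
Consider the following eight subsets of $\{1,\dots,6\}$:
\[
123,\quad125,\quad134,\quad145,\quad246,\quad356,\quad234,\quad245 .
\]
Query the point $1$. Then query $2$ if the answer is yes, and $6$ if it is no. This splits the sets into four pairs, so the class has Littlestone dimension $3$. Any two of the eight sets intersect.

Now take $r$ disjoint copies of the ground set, and let $\cH$ consist of the unions of one set from each copy. Stacking the trees gives $\Ldim(\cH)\ge3r$. Any $h,h'\in\cH$ satisfy $|h\setminus h'|\le2r$. A half-graph of length $t$ has $|h_1\setminus h_t|\ge t-1$, so $\tdim(\cH)\le2r+1$.
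\end{example}

Thus the largest Littlestone dimension of a class of threshold dimension at most $k$ lies between $\frac32k-O(1)$ and $O(k\log^2k)$.

\begin{thebibliography}{99}

\bibitem{ALMM19}
N.~Alon, R.~Livni, M.~Malliaris, and S.~Moran.
Private PAC learning implies finite Littlestone dimension.
In \emph{Proceedings of STOC}, 2019.

\bibitem{Bha21}
S.~Bhaskar.
Thicket density.
\emph{Journal of Symbolic Logic} 86, 2021. arXiv:1702.03956.

\bibitem{CT26}
G.~Conant and C.~Terry.
Encoding orders and trees in real-valued functions.
arXiv:2607.21761, 2026.

\bibitem{CJ26}
L.~N.~Coregliano and F.~G.~Jeronimo.
Stable regularity lemmas: efficient algorithms and essentially tight Littlestone bounds.
arXiv:2609.25127, 2026.

\bibitem{HL26}
P.~Hatami and C.~Lalov.
Littlestone dimension and its dual.
arXiv:2611.26721, 2026.

\bibitem{Hod81}
W.~Hodges.
Encoding orders and trees in binary relations.
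\emph{Mathematika} 28, 1981.

\bibitem{Lit88}
N.~Littlestone.
Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm.
\emph{Machine Learning} 2, 1988.

\bibitem{MM24}
M.~Malliaris and S.~Moran.
Model theory and agnostic online learning via excellent sets.
\emph{Transactions of the American Mathematical Society}, 2024. arXiv:2108.05569.

\bibitem{MS14}
M.~Malliaris and S.~Shelah.
Regularity lemmas for stable graphs.
\emph{Transactions of the American Mathematical Society} 366, 2014.

\bibitem{MT18}
M.~Malliaris and C.~Terry.
On unavoidable induced subgraphs in large prime graphs.
arXiv:1511.02544.

\bibitem{MY26}
S.~Moran and C.~Yan.
Nearly linear private learning of Littlestone classes.
arXiv:2610.23160, 2026.

\bibitem{Sau72}
N.~Sauer.
On the density of families of sets.
\emph{Journal of Combinatorial Theory, Series A} 13, 1972.

\bibitem{She72}
S.~Shelah.
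A combinatorial problem; stability and order for models and theories in infinitary languages.
\emph{Pacific Journal of Mathematics} 41, 1972.

\bibitem{She90}
S.~Shelah.
\emph{Classification Theory and the Number of Nonisomorphic Models}.
Second edition, North-Holland, 1990.

\end{thebibliography}

\end{document}
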